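# Sharp bounds for higher Laplace and Schrödinger eigenvalues on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed Riemannian surface and $q$ a bounded potential with mean value $\bar q$. We prove that the eigenvalues $\lambda_0<\lambda_1\le\cdots$ of $-\Delta+q$ satisfy
$$(\lambda_k-\bar q)\operatorname{Area}(M)\le 8\pi k+4\pi\,(2-\chi(M)).$$
Already for $q=0$, the constant is optimal for every non-orientable topological type and every $k\ge 2-\chi(M)$. In particular, this completes the solution of the isoperimetric problem for all Laplace eigenvalues on the Klein bottle. The proof is direct, and it also gives explicit bounds on Kähler manifolds.

## 1. Introduction

All manifolds are compact and connected, and $\Delta=\operatorname{div}\nabla$. For a real potential $q\in L^\infty(M)$, let
$$\lambda_0(q)<\lambda_1(q)\le\lambda_2(q)\le\cdots$$
be the eigenvalues of $-\Delta+q$, with Neumann conditions if $\partial M\neq\emptyset$. We write $|M|$ for the volume and $\bar q$ for the mean value of $q$.

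El Soufi and Moukadem [EM] studied these functionals on potentials with fixed mean value (our $\lambda_k$ is their $\lambda_{k+1}$). They showed that critical potentials come from harmonic maps into spheres. The underlying extremal question is how large $\lambda_k(q)-\bar q$ can be. On surfaces it contains the isoperimetric problem for Laplace eigenvalues, which asks for
$$\Lambda_k(M)=\sup_g\ \lambda_k(-\Delta_g)\operatorname{Area}(M,g).$$
The supremum over a conformal class is denoted $\Lambda_k(M,[g])$.

For a closed surface let $c=2-\chi(M)$ be its Euler genus. Thus $c=2\gamma$ for the orientable surface $\Sigma_\gamma$ of genus $\gamma$. The connected sum $N_c$ of $c$ projective planes has Euler genus $c$. For a surface with boundary, $c$ is the Euler genus after capping off the boundary with discs.

### Previous results

The value of $\Lambda_1$ is known for the sphere [He], the projective plane [LY], the torus [Na], the Klein bottle [JNP, EGJ, CKM] and $\Sigma_2$ [NS]. For $k\ge2$, to our knowledge, the known values are:

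- $\Lambda_k(S^2)=8\pi k$, by Karpukhin, Nadirashvili, Penskoi and Polterovich [KNPP1];
- $\Lambda_k(\mathbb{RP}^2)=8\pi k+4\pi$, by Karpukhin [Kar];
- $\Lambda_2(T^2)=8\pi^2/\sqrt3+8\pi$, in a recent preprint of Pigazzini [Pi].

The first two results rest on the existence theory for maximal metrics and on the twistor theory of harmonic spheres.

For general surfaces, Korevaar [Kor] proved $\Lambda_k\le C(c+1)k$, and Hassannezhad [Has] proved $\Lambda_k\le C(k+c)$, with non-sharp constants. Grigor'yan, Nadirashvili and Sire [GNS] transferred such bounds to arbitrary potentials. The best explicit general bounds known to us are those of [KNPP2]:
$$\Lambda_k(\Sigma_\gamma)\le 8\pi k\Big\lfloor\frac{\gamma+3}2\Big\rfloor,\qquad \Lambda_k(N_c)\le16\pi k\Big\lfloor\frac{c+2}2\Big\rfloor .$$
For $k=1$ the first is the Yang–Yau inequality [YY]. For the conformal class of the torus of reduced modulus $a+ib$, Kang [Kan] recently obtained the bound $8\pi k+(2\pi^2/b)\lceil k/2\rceil$.

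### New results

**Theorem A.** *Let $M$ be a compact Riemannian surface of Euler genus $c$, with smooth, possibly empty, boundary. For all $q\in L^\infty(M)$ and $k\ge1$,*
$$(\lambda_k(q)-\bar q)\,|M|\le 8\pi k+4\pi c. \tag{1}$$
*If $M$ is closed, equality is possible only when $k=1$ and $M$ is a sphere or a projective plane.*

The cases $c=0$ and $c=1$ recover the bounds of [KNPP1] and [Kar], which are not used in the proof.

**Theorem B.** *For all $k\ge c\ge1$,*
$$\Lambda_k(N_c)=8\pi k+4\pi c .$$
*The supremum is approached by metrics degenerating to $c$ round projective planes and $k-c$ round spheres. It is not attained if $k\geq 2$. In particular, the Klein bottle $\mathbb K$ satisfies*
$$\Lambda_k(\mathbb K)=8\pi(k+1)\qquad\text{for all }k\ge2 .$$

Since $\Lambda_1(\mathbb K)$ is known, all the numbers $\Lambda_k(\mathbb K)$ are now determined.

The orientable case of (1) is a special case of a theorem in all dimensions. For a holomorphic line bundle $L$ on a closed Kähler manifold $(X,\omega)$ of complex dimension $n$, put $h^0(L)=\dim H^0(X,L)$ and
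$$\deg L=\int_X c_1(L)\wedge\frac{\omega^{n-1}}{(n-1)!}.$$

**Theorem C.** *For all $q\in L^\infty(X)$ and $1\le k<h^0(L)$,*
$$(\lambda_k(q)-\bar q)\,|X|\le8\pi\deg L .$$

**Corollary D.**

1. *On every closed Riemannian surface $(M,g)$,*
$$8\pi k\le\Lambda_k(M,[g])\le\sup_q\,(\lambda_k(q)-\bar q)|M|\le8\pi k+4\pi c,$$
*and $\Lambda_k(M,[g])-8\pi k$ converges as $k\to\infty$.*
2. *For all $k\ge1$ and $\gamma\ge0$,*
$$\Lambda_k(\Sigma_\gamma)\le8\pi\Big(k+\Big\lceil \frac{k\gamma}{k+1}\Big\rceil\Big).$$
*If $k\ge\gamma$, then*
$$\Big(\frac{8\pi^2}{\sqrt3}-8\pi\Big)\gamma\le\Lambda_k(\Sigma_\gamma)-8\pi k\le8\pi\gamma .$$
3. *If $A$ is very ample on $X$ and $[\omega]=c_1(A)$, then $\lambda_k(q)\le\bar q+8\pi n\lceil (n!\,k)^{1/n}\rceil$.*

Part 1 determines the supremum in the problem of [EM] on every closed surface, up to an error independent of $k$.

Part 2 extends the Yang–Yau inequality to all $k$. It places $\Lambda_k(T^2)$ within $1.49\pi$ of the value $8\pi^2/\sqrt3+8\pi(k-1)$ conjectured by Kao, Lai and Osting [KLO], uniformly in $k$. We do not prove that conjecture, and we do not determine $\Lambda_k(N_c)$ for $k<c$.

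Part 3 has the growth rate of Weyl's law. Earlier Kähler bounds are due to Bourguignon, Li and Yau [BLY] for $\lambda_1$, and to Kokarev [Kok] and Yuan [Yu] for higher eigenvalues.

### Method

As in [He, YY, BLY], the test functions come from holomorphic sections. We write the potential as the curvature of a Hermitian metric on the line bundle. This lets us use test functions that are quadratic in the sections, with no denominator (Section 3). Some of the orthogonality conditions then become holomorphic equations. By the Lefschetz principle, each of these costs one degree of connectivity instead of two, and enough connectivity remains to solve the other conditions by a Borsuk–Ulam argument (Section 2). Non-orientable surfaces are handled with quaternionic line bundles (Section 4).

## 2. A Borsuk–Ulam lemma for complex quadrics

**Lemma 1.** *Let $k,m\ge1$. Let $P_1,\dots,P_k$ be complex quadratic forms on $\mathbb C^N$, and let $K$ be their common zero set in the unit sphere $S$. Let $\sigma:K\to K$ be a continuous involution, and let $G:K\to\mathbb R^m$ be continuous with $G\circ\sigma=-G$. If $k+m<N$, then $G$ has a zero.*

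*Proof.* We use coefficients in $\mathbb Z/2$. The set $K$ is nonempty because $k<N$. We first show that
$$\tilde H^i(K)=0\qquad\text{for }0\le i\le N-k-2. \tag{2}$$
This is a cohomological form of a theorem of Hamm [Ham], and we include the proof.

We claim that a union of $j$ sets of the form $\{P\ne0\}\subset\mathbb C^N$, with $P$ a polynomial, has $H_p=0$ for $p\ge N+j$. One such set is either empty or a smooth affine variety of dimension $N$. By the Andreotti–Frankel theorem [Mi, §7], the latter has the homotopy type of a CW complex of dimension at most $N$. This proves the case $j=1$. The intersection of $\{P\neq0\}$ with a union of $j-1$ such sets is again a union of $j-1$ such sets. The claim therefore follows by induction from the Mayer–Vietoris sequence.

Now $S\setminus K$ is a deformation retract of $\bigcup_l\{P_l\ne0\}$, and $K$ is a compact real algebraic set, hence triangulable. If $K\ne S$, Alexander duality gives $\tilde H^i(K)\cong\tilde H_{2N-2-i}(S\setminus K)$, and (2) follows. If $K=S$, then (2) is clear.

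Suppose that $G$ has no zero. Then $\sigma$ is free, and $G/|G|$ induces a map $K/\sigma\to\mathbb{RP}^{m-1}$. The class $w\in H^1(K/\sigma)$ of the double cover is pulled back by this map, so $w^m=0$.

On the other hand, (2) holds for $0\le i\le m-1$. Hence $K$ is connected and $w\ne0$. The Gysin sequence
$$H^i(K)\longrightarrow H^i(K/\sigma)\xrightarrow{\ \smile w\ }H^{i+1}(K/\sigma)$$
shows that multiplication by $w$ is injective for $1\le i\le m-1$. Thus $w^m\ne0$, a contradiction. ∎

## 3. An energy inequality

Let $L$ be a holomorphic line bundle on a closed Kähler manifold $X$. Let $V\in L^\infty(X)$ satisfy $\int_XV=8\pi\deg L$. For scalar or vector-valued functions put
$$Q(f)=\int_X\big(|\nabla f|^2-V|f|^2\big).$$

Choose a smooth Hermitian metric $h_0$ on $L$. The function $V_0=-2\Delta\log|e|^2_{h_0}$ does not depend on the local holomorphic frame $e$. By the Chern–Weil formula, $\int_X V_0=8\pi\deg L$. So the equation $2\Delta\psi=V_0-V$ has a unique solution of mean zero, and this solution lies in $W^{2,p}$ for all $p<\infty$. The metric $h=\exp(\psi)h_0$ satisfies
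$$2\Delta\log|e|_h^2=-V \tag{3}$$
for every local holomorphic frame $e$. From now on, $\langle\cdot,\cdot\rangle$ is the pointwise product given by $h$, linear in the first argument.

For holomorphic sections $u_1,\dots,u_4$ of $L$, not all zero, put $\rho=\sum_j|u_j|^2$ and
$$F=\Big(|u_1|^2+|u_3|^2-|u_2|^2-|u_4|^2,\ \ 2\langle u_1,u_2\rangle+2\langle u_4,u_3\rangle,\ \ 2\langle u_1,u_4\rangle-2\langle u_2,u_3\rangle\Big). \tag{4}$$
Thus $F$ maps $X$ to $\mathbb R\oplus\mathbb C\oplus\mathbb C=\mathbb R^5$. Both $\rho$ and $F$ lie in $W^{2,p}$ for all $p<\infty$.

**Lemma 2.** *We have $|F|=\rho$. On $\{\rho>0\}$ the map $\Phi=F/\rho$ satisfies*
$$|\nabla\Phi|^2\le V+2\Delta\log\rho\quad\text{a.e.} \tag{5}$$
*Moreover,*
$$Q(F)\le-3\int_X|\nabla\rho|^2. \tag{6}$$

*Proof.* Let $B:\mathbb C^4\to\mathbb R^5$ be the real quadratic map given by formula (4). The identity
$$|v_1\bar v_2+v_4\bar v_3|^2+|v_1\bar v_4-v_2\bar v_3|^2=(|v_1|^2+|v_3|^2)(|v_2|^2+|v_4|^2)$$
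gives $|B(v)|=|v|^2$. Hence $|F|=\rho$.

Since $dB_v(w)=\frac12\big(B(v+w)-B(v-w)\big)$, we have $|dB_v(w)|\le|v|^2+|w|^2$. Rescaling $w$ gives $|dB_v(w)|\le2|v||w|$.

The map $\beta(v)=B(v)/|v|^2$ is invariant under multiplication by $\mathbb C^*$. (It is the twistor projection $\mathbb{CP}^3\to S^4$; see [Br].) Therefore
$$|d\beta_v(w)|\le 2|w^\perp|/|v|,$$
where $w^\perp$ is the component of $w$ Hermitian-orthogonal to $v$.

Near a point where $\rho>0$, write $u_j=v_je$ with $v$ holomorphic, so that $\Phi=\beta\circ v$. Choose holomorphic coordinates $z_\alpha=x_\alpha+iy_\alpha$ that are orthonormal at the point. Since $X$ is Kähler, $\Delta=4\sum_\alpha\partial_\alpha\bar\partial_\alpha$ there. Also $\partial_{x_\alpha}v=\partial_\alpha v$ and $\partial_{y_\alpha}v=i\partial_\alpha v$. Thus
$$|\nabla\Phi|^2\le8\sum_\alpha\frac{|(\partial_\alpha v)^\perp|^2}{|v|^2}=2\Delta\log|v|^2 .$$
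As $\rho=|v|^2|e|_h^2$, equation (3) gives (5).

The set $\{\rho=0\}$ has measure zero. Using $F=\rho\Phi$ and $|\Phi|=1$, we obtain almost everywhere
$$|\nabla F|^2=|\nabla\rho|^2+\rho^2|\nabla\Phi|^2\le V\rho^2+2\rho\Delta\rho-|\nabla\rho|^2 .$$
Integration by parts on $X$ gives (6). ∎

## 4. Quaternionic line bundles

Let $M$ be a closed non-orientable Riemannian surface of Euler genus $c$. Its oriented double cover $X$, with the lifted metric, is a Riemann surface of genus $c-1$. The deck transformation $\tau$ is an antiholomorphic isometry.

A holomorphic line bundle $L\to X$ is *quaternionic* if it carries an antiholomorphic, fibrewise antilinear map $\hat\tau:L\to L$ that covers $\tau$ and satisfies $\hat\tau^2=-1$. In that case
$$(Js)(x)=\hat\tau\big(s(\tau x)\big)$$
defines an antilinear operator on $H^0(X,L)$ with $J^2=-1$. In particular, $h^0(L)$ is even. The following facts are classical.

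**Lemma 3.** *For every integer $k$ there is a quaternionic line bundle of degree $2k+c$ on $X$. If $c\ge2$, there are two such bundles that are not holomorphically isomorphic.*

*Proof.* The rank-three bundle $(X\times\mathbb R^3)/\big((x,v)\sim(\tau x,-v)\big)$ over the surface $M$ has a nowhere vanishing smooth section. So there is a smooth map $p:X\to S^2=\mathbb{CP}^1$ intertwining $\tau$ with the antipodal map. The antipodal map is induced by the antiunitary map $j(z,w)=(-\bar w,\bar z)$, which satisfies $j^2=-1$.

Let $L_0\subset X\times\mathbb C^2$ be the pullback by $p$ of the tautological bundle, and put $\hat\tau(x,v)=(\tau x,jv)$. The connection on $L_0$ obtained by orthogonal projection commutes with $\hat\tau$. Since $X$ is a curve, its $(0,1)$-part defines a holomorphic structure. This makes $L_0$ quaternionic.

If $D$ is a $\tau$-invariant divisor, the action of $J$ on meromorphic sections makes $L_0(D)$ quaternionic. Take $D=m(x_0+\tau x_0)$. For large $m$, Riemann–Roch gives
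$$h^0(L_0(D))=\deg L_0+2m+2-c .$$
This number is even, so $\deg L_0\equiv c\pmod 2$. A suitable $m\in\mathbb Z$ now gives a bundle $L$ of degree $2k+c$.

If $c\ge2$, there is a holomorphic one-form $\alpha\ne0$ on $X$. Suppose that $x+\tau x$ is linearly equivalent to $x_0+\tau x_0$ for every $x$. By Abel's theorem, $\int_{x_0}^x\alpha+\int_{\tau x_0}^{\tau x}\alpha$ is then constant near $x_0$. Hence $\alpha+\tau^*\alpha=0$ there. This is impossible, because $\tau^*\alpha$ has type $(0,1)$. So for some $x$ the bundle $L(x+\tau x-x_0-\tau x_0)$ is not isomorphic to $L$. ∎

Suppose that $L$ is quaternionic and $V$ is $\tau$-invariant. In Section 3 we then choose $h_0$ to be $\hat\tau$-invariant, by averaging. It follows that $V_0$, $\psi$ and $h$ are invariant, and so
$$\langle Jt,Js\rangle=\langle s,t\rangle\circ\tau . \tag{7}$$

## 5. Proof of the upper bounds

Fix $k\ge1$. We treat two settings together.

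**(I)** $M=X$ is a closed Kähler manifold and $h^0(L)\ge k+1$. Here we put $J=0$.

**(II)** $M=X/\tau$ is a closed non-orientable surface, $L$ is quaternionic, and $h^0(L)\ge2k+2$. We identify functions on $M$ with $\tau$-invariant functions on $X$.

Given $q\in L^\infty(M)$, put
$$V=\frac{8\pi\deg L}{|X|}+\bar q-q ,$$
and give $L$ the metric satisfying (3). The eigenvalues of $-\Delta-V$ on $M$ are
$$\mu_l=\lambda_l(q)-\bar q-\frac{8\pi\deg L}{|X|}.$$
Let $\phi_0>0,\phi_1,\phi_2,\dots$ be corresponding real orthogonal eigenfunctions. Let $W$ be the space of functions in $H^1(M)$ that are $L^2$-orthogonal to $\phi_0,\dots,\phi_{k-1}$. Then
$$Q(f)\ge\mu_k\int_Xf^2\qquad\text{for }f\in W. \tag{8}$$

**Proposition 4.** *In both settings, $\mu_k\le0$.*

*Proof.* For $s,t\in\mathcal H:=H^0(X,L)$ define
$$[s,t]=\langle s,t\rangle+\langle Jt,Js\rangle .$$
This is a function on $M$; in setting (II) this follows from (7). It is linear in $s$ and antilinear in $t$. It satisfies
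$$[t,s]=\overline{[s,t]},\qquad [s,Jt]=\langle s,Jt\rangle-\langle t,Js\rangle=-[t,Js]. \tag{9}$$
With $(u_1,u_2,u_3,u_4)=(s,t,Js,Jt)$, the functions of Lemma 2 become
$$\rho=[s,s]+[t,t],\qquad F=\big([s,s]-[t,t],\ 2[s,t],\ 2[s,Jt]\big). \tag{10}$$
We look for $(s,t)\ne0$ such that all real components of $F$ lie in $W$.

Give $\mathcal H^2$ the complex structure $z\cdot(s,t)=(zs,\bar zt)$ and the $L^2$ norm. Its complex dimension is $N=2h^0(L)$. For this structure,
$$P_l(s,t)=\int_X[s,t]\,\phi_l,\qquad 0\le l<k,$$
are complex quadratic forms. Let $K$ be their common zero set in the unit sphere. By (9), the involution $\sigma(s,t)=(t,s)$ conjugates each $P_l$, so it preserves $K$. Again by (9), the map
$$G(s,t)=\Big(\int_X\big([s,s]-[t,t]\big)\phi_l,\ \ \int_X[s,Jt]\,\phi_l\Big)_{0\le l<k}$$
satisfies $G\circ\sigma=-G$.

In setting (I) the second entries vanish. So $G$ takes values in $\mathbb R^k$, and $k+k<2k+2\le N$.

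In setting (II), $G$ takes values in $\mathbb R^{3k}$, and $k+3k<4k+4\le N$.

In both settings, Lemma 1 gives a point $(s,t)\in K$ with $G(s,t)=0$. All components of the corresponding $F$ lie in $W$. By (8) and (6),
$$\mu_k\int_X\rho^2\le Q(F)\le-3\int_X|\nabla\rho|^2\le0 . \tag{11}$$
Since $\rho\not\equiv0$, we conclude that $\mu_k\le0$. ∎

Setting (I) is exactly **Theorem C**.

**Proof of (1) for closed surfaces.** If $M$ is orientable of genus $\gamma$, take any $L$ of degree $k+\gamma$. Riemann–Roch gives $h^0(L)\ge k+1$, and $8\pi\deg L=8\pi k+4\pi c$.

If $M$ is non-orientable, take a quaternionic $L$ of degree $2k+c$. Since $X$ has genus $c-1$, Riemann–Roch gives $h^0(L)\ge2k+2$. As $|X|=2|M|$, Proposition 4 gives
$$(\lambda_k(q)-\bar q)|M|\le4\pi(2k+c).\qquad∎$$

**Proof of (1) for surfaces with boundary.** Cap off the boundary and extend the metric smoothly, obtaining a closed surface $\hat M$. Put $V=(8\pi k+4\pi c)/|M|+\bar q-q$ on $M$, and $V=0$ on the caps.

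Apply the closed case to the potential $-V$. It gives a $(k+1)$-dimensional subspace of $H^1(\hat M)$ on which
$$\int_{\hat M}|\nabla f|^2\le\int_MVf^2 .$$
An element of this subspace that vanishes on $M$ is constant, hence zero. So the restrictions to $M$ form a $(k+1)$-dimensional space on which $\int_M(|\nabla f|^2-Vf^2)\le0$. The min–max principle gives (1). ∎

## 6. The equality case

We use the following standard polarization fact.

**(P)** *If $s_1,\dots,s_m$ are linearly independent holomorphic sections of a Hermitian line bundle over a connected Riemann surface, then the functions $\langle s_i,s_j\rangle$ are linearly independent over $\mathbb C$.*

Indeed, in a local frame a relation reads $\sum a_{ij}s_i(z)\overline{s_j(z)}=0$. Comparing Taylor coefficients gives $\sum a_{ij}s_i(z)\overline{s_j(w)}=0$ for all $z,w$, so all $a_{ij}$ vanish. Thus an identity between sums of functions $\langle s,t\rangle$ implies the same identity between the tensors $s\otimes\bar t$.

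Suppose that $M$ is closed and that equality holds in (1). Then $\mu_k=0$ for every bundle $L$ allowed in the proof of (1). By the spectral theorem,
$$f\in W,\quad Q(f)\le0\quad\Longrightarrow\quad\Delta f+Vf=0. \tag{12}$$
Since $Q\ge0$ on $W$, the same holds for vector-valued $f$ with components in $W$.

Let $(s,t)$ be the pair found in Proposition 4. By (11), $Q(F)=0$ and $\rho$ is constant. We normalize so that $\rho\equiv1$. In a local frame we then have $|e|_h^2=|v|^{-2}$, so $h$ is smooth. By (3), so is $V$. By (12), $\Delta F+VF=0$.

### Step 1: $c\le1$

Suppose that $c\ge2$. Then there are two non-isomorphic choices $L,L'$ of the bundle. This follows from Lemma 3 if $M$ is non-orientable, and from the nontriviality of the Jacobian if $M$ is orientable. Both choices give the same $V$. We obtain holomorphic sections with $\sum|u_j|^2=\sum|u_j'|^2=1$.

By (3), the induced metric on $L'\otimes L^{-1}$ is flat. On a small disc this bundle therefore has a holomorphic section $e$ of norm one. By (P),
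$$\sum_j u_j'\otimes\overline{u_j'}=\sum_j eu_j\otimes\overline{eu_j}$$
on the disc. Hence the $u_j'$ and the $eu_j$ span the same space there. So there are nonzero global holomorphic sections $a$ of $L$ and $a'$ of $L'$ with $a'=ea$ on the disc.

The function $\log(|a'|/|a|)$ is harmonic away from the finitely many zeros of $a$ and $a'$. It vanishes on an open set, so it vanishes identically. Thus $a$ and $a'$ have the same divisor, and $L\cong L'$. This is a contradiction.

### Step 2: $k=1$

We count infinitesimal deformations, in the spirit of the index comparison in [Kar]. Put $r=3$ in setting (I) and $r=5$ in setting (II). Then $F$ takes values in $\mathbb R^r$, and
$$\dim_{\mathbb R}\mathcal H^2\ge2(r-1)(k+1).$$

Let $U$ be the complex span of $s,t,Js,Jt$. We claim that $\dim U=r-1$, so that $u_1,\dots,u_{r-1}$ is a basis of $U$. In setting (II) the space $U$ is $J$-invariant and so has even dimension. If the claim fails, then in either setting $t=\alpha s+\alpha' Js$ for some $\alpha,\alpha'\in\mathbb C$, after possibly swapping $s$ and $t$. Since $[s,Js]=0$, and $[Js,Js]=[s,s]$ in setting (II), both $F$ and $\rho$ are constant multiples of $[s,s]$. Then $F$ is a constant unit vector, which contradicts $\int F\phi_0=0$.

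For $(a,b)\in\mathcal H^2$ and small real $\varepsilon$, define $\rho_\varepsilon$ and $F_\varepsilon$ by (10) for the pair $(s+\varepsilon a,t+\varepsilon b)$. Put $\Phi_\varepsilon=F_\varepsilon/\rho_\varepsilon$. A dot denotes the derivative at $\varepsilon=0$. By (5),
$$D_\varepsilon:=V+2\Delta\log\rho_\varepsilon-|\nabla\Phi_\varepsilon|^2\ge0,\qquad Q(\Phi_\varepsilon)=-\int_XD_\varepsilon\le0 .$$
Since $\Phi_0=F$ and $Q(F)=0$, we have $D_0=0$. Hence $\dot D=0$, that is,
$$\Delta\dot\rho=\nabla F\cdot\nabla\dot\Phi . \tag{13}$$
Since $\Delta F+VF=0$, we also have $Q(\Phi_\varepsilon-F)=Q(\Phi_\varepsilon)\le0$. Therefore $Q(\dot\Phi)\le0$.

Let $T$ be the real vector space of pairs $(a,b)$ for which all components of $\dot\Phi$ lie in $W$. It is defined by $rk$ linear conditions, so
$$\dim T\ge2(r-1)(k+1)-rk=(r-2)k+2r-2. \tag{14}$$

Let $(a,b)\in T$. By (12), $\Delta\dot\Phi+V\dot\Phi=0$. Applying $\Delta$ to the identity $F\cdot\dot\Phi=0$ gives $\nabla F\cdot\nabla\dot\Phi=0$. By (13), $\dot\rho$ equals a constant $\kappa$. Writing this as $\dot\rho=\kappa\rho$ and using (P), we get
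$$\sum_{j=1}^{r-1}\big(\dot u_j\otimes\overline{u_j}+u_j\otimes\overline{\dot u_j}\big)=\kappa\sum_{j=1}^{r-1}u_j\otimes\overline{u_j}.$$
Project the first tensor factor to $\mathcal H/U$. Since the $u_j$ are independent, each $\dot u_j$ lies in $U$. Thus $T\subset U^2$, and $\dim_{\mathbb R}U^2=4(r-1)$.

Now consider on $U^2$ the real-linear map
$$(a,b)\longmapsto\dot\rho=2\operatorname{Re}\big([a,s]+[b,t]\big).$$
Evaluating it on $(s,\pm t)$, $(zt,0)$ and $(zJt,0)$, for $z\in\mathbb C$, shows that its image contains $\rho$ and the $r$ components of $F$. These $r+1$ functions are linearly independent by (P). The map sends $T$ into the line of constants. Therefore
$$\dim T\le4(r-1)-r=3r-4 .$$
Together with (14) this gives $(r-2)k\le r-2$, so $k=1$. This completes the proof of **Theorem A**. ∎

## 7. Lower bounds and consequences

We use a standard gluing construction; compare [CE].

**Lemma 5.** *For closed surfaces $M_1,\dots,M_k$,*
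$$\Lambda_k(M_1\#\cdots\#M_k)\ge\sum_j\Lambda_1(M_j).$$

*Proof.* Choose a metric on each $M_j$ with $\lambda_1=1$ and area close to $\Lambda_1(M_j)$. Eigenvalues and area are continuous under uniform convergence of metrics. So we may assume that each metric is flat near the points where we will glue.

Remove discs of radius $\varepsilon$ about these points, and join the surfaces in a chain along the boundary circles. This gives a continuous metric on the connected sum, which is a uniform limit of smooth metrics.

The disjoint union of the $k$ pieces has exactly $k$ zero Neumann eigenvalues. By Neumann bracketing, $\lambda_k$ of the glued surface is at least the smallest positive Neumann eigenvalue of the pieces. As the holes shrink, the Neumann eigenvalues of each piece converge to the eigenvalues of the closed surface [RT]. So this lower bound tends to $1$ as $\varepsilon\to0$, while the total area tends to $\sum_j|M_j|$. ∎

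**Proof of Theorem B.** The surface $N_c$ is the connected sum of $c$ projective planes and $k-c$ spheres. Their round metrics have $\lambda_1\cdot\operatorname{Area}$ equal to $12\pi$ and $8\pi$ respectively. Lemma 5 gives
$$\Lambda_k(N_c)\ge12\pi c+8\pi(k-c)=8\pi k+4\pi c .$$
Theorem A with $q=0$ gives the reverse inequality, and it shows that no metric attains this value when $k\ge2$. ∎

**Proof of Corollary D.**

*Part 1.* Let $wg$ be a metric conformal to $g$, with $k$-th eigenvalue $\lambda$. By conformal invariance of the Dirichlet integral, $q=-\lambda w$ satisfies $\lambda_k(q)=0$ on $(M,g)$. Hence $(\lambda_k(q)-\bar q)|M|=\lambda\operatorname{Area}(M,wg)$. This proves the middle inequality, and the last one is Theorem A.

Colbois and El Soufi [CE] proved that $\Lambda_1(M,[g])\ge8\pi$ and $\Lambda_{k+1}(M,[g])\ge\Lambda_k(M,[g])+8\pi$. So the sequence $\Lambda_k(M,[g])-8\pi k$ is nonnegative and nondecreasing. It is bounded by $4\pi c$, so it converges.

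*Part 2.* The Brill–Noether existence theorem [ACGH, Ch. V] states that every compact Riemann surface of genus $\gamma$ has a line bundle of degree $d$ with $h^0\ge k+1$ whenever $\gamma\ge(k+1)(\gamma-d+k)$. This holds for $d=k+\lceil k\gamma/(k+1)\rceil$, so Theorem C gives the upper bounds. For the lower bound, apply Lemma 5 to $\gamma$ tori and $k-\gamma$ spheres. The equilateral flat torus has $\lambda_1\cdot\operatorname{Area}=8\pi^2/\sqrt3$.

*Part 3.* A generic linear projection gives a finite surjective map $X\to\mathbb{CP}^n$ that pulls $\mathcal O(1)$ back to $A$. Hence
$$h^0(A^m)\ge\binom{m+n}{n}>\frac{m^n}{n!}.$$
Also $\deg A^m=mn|X|$. Apply Theorem C to $L=A^m$ with $m=\lceil(n!\,k)^{1/n}\rceil$. ∎
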